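\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[linktocpage]{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Calder\'on's commutator and Riesz transforms on Lipschitz graphs over general Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the theorems of Calder\'on and of Coifman, McIntosh and Meyer hold on every complete Riemannian manifold $M$, with constants independent of $M$ and of its dimension. For every bounded Lipschitz function $a$ and every $p\in(1,\infty)$,
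$$\|\Delta^{1/2}(af)-a\Delta^{1/2}f\|_p\le C_p\|\nabla a\|_\infty\|f\|_p.$$
The Riesz transform on an arbitrary Lipschitz graph in $M\times\RR$ is of weak type $(1,1)$ and bounded on $L^p$ for $p\in(1,2]$, and its vertical component is bounded for all $p\in(1,\infty)$. The case of a flat graph is the recently solved Coulhon--Duong conjecture. For Lipschitz graphs in $\RR^{n+1}$ we obtain dimension free bounds for the whole transform and all $p\in(1,\infty)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $M$ is a connected complete Riemannian manifold, $\nabla$ is its gradient and $\Delta\ge0$ its Laplacian. Since the work of Strichartz \cite{Str}, one would like to know how much of the Euclidean theory of singular integrals survives when nothing is assumed about $M$. The test case has been the Riesz transform $\nabla\Delta^{-1/2}$. It can be unbounded on $L^p$ for every $p>2$ (see \cite{CD99,CCFR}), and Coulhon and Duong \cite{CD03} conjectured that it is always bounded for $p\in(1,2]$. In this range Ouhabaz \cite{Ouh} proved
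\begin{equation}\label{ouh}
\|\nabla f\|_p^2\le C_\epsilon\|\Delta^{\frac12+\epsilon}f\|_p\|\Delta^{\frac12-\epsilon}f\|_p,\qquad 0<\epsilon\le\tfrac12.
\end{equation}
The conjecture was then settled by R.~Chen, Jiang, B.~Li and H.-Q.~Li \cite{CJLL} with the obstacle method of Ouyang, Spector and Stockdale \cite{OSS}. For $p>2$ under a pointwise gradient estimate, see \cite{CDLY}.

All these results start from the identity $\|\nabla f\|_2=\|\Delta^{1/2}f\|_2$. In $\RR^n$ the theory goes much further, to operators for which the $L^2$ estimate is itself the main difficulty. The basic examples are Calder\'on's commutator \cite{Cal65}, and the Cauchy integral and Riesz transforms on a Lipschitz graph. The latter were treated by Calder\'on \cite{Cal77} for small Lipschitz constants and by Coifman, McIntosh and Meyer \cite{CMM} in general. These theorems have been extended to pseudodifferential operators and compact manifolds \cite{CM,MT}, and to elliptic operators with measurable coefficients \cite{AAAHK,CDH}. The proofs rely on volume doubling and on off-diagonal estimates, and their constants depend on the dimension.

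\smallskip
We show that both theorems hold on every $M$. For $p\in(1,\infty)$ and $a$ bounded and Lipschitz, we prove
\begin{equation}\label{comm}
\|[\Delta^{1/2},a]f\|_p\le C_p\|\nabla a\|_\infty\|f\|_p,
\end{equation}
where $C_p$ depends only on $p$. This follows from a result on Riesz transforms. For a bounded measurable vector field $X$, put
\begin{equation}\label{TX}
T_X=\int_0^\infty e^{-t\Delta^{1/2}}\,X\cdot\nabla\,e^{-t\Delta^{1/2}}\,dt.
\end{equation}
This operator solves $T_X\Delta^{1/2}+\Delta^{1/2}T_X=X\cdot\nabla$, so it is a symmetrized form of $\frac12X\cdot\nabla\Delta^{-1/2}$. Theorem \ref{thmA} states that, unlike the Riesz transform, it is bounded on $L^p$ for \emph{all} $p\in(1,\infty)$ on every manifold.

Next let $a$ be any real Lipschitz function, $L=\|\nabla a\|_\infty$, and let $\Sigma\subset M\times\RR$ be its graph. Consider the single layer potential
$$u(x,t)=\int_M G_\kappa\big((x,t),(y,a(y))\big)h(y)\,dy,$$
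where $G_\kappa$ is the kernel of $(\Delta-\partial_t^2+\kappa^2)^{-1}$. The parameter $\kappa>0$ is there because $M\times\RR$ need not have a Green function; none of our bounds depends on it. Let $\cR_\pm h$ be the boundary values on $\Sigma$ of the full gradient of $u$, from above and from below. We prove in Theorems \ref{thmB} and \ref{thmC} that they exist, that $\cR_\pm$ is of weak type $(1,1)$, and that
\begin{equation}\label{cmm}
\|\cR_\pm h\|_p\le C(p,L)\|h\|_p,\qquad 1<p\le2.
\end{equation}
There is no restriction on $L$. For $a=0$ we have $2\cR_\pm h=(\nabla(\Delta+\kappa^2)^{-1/2}h,\mp h)$. Thus \eqref{cmm} contains the Coulhon--Duong conjecture, and the range of $p$ is optimal. The vertical component of $\cR_\pm$ is nevertheless bounded for all $p\in(1,\infty)$. For $M=\RR^n$ the same is true of $\cR_\pm$ itself, with a constant independent of $n$. This extends Stein's dimension free theorem \cite{St83} from hyperplanes to Lipschitz graphs. To our knowledge, the independence of the dimension in \eqref{comm} and \eqref{cmm} is new even in Euclidean space.

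\smallskip
The proof of \eqref{ouh} writes $|\nabla f|^2$ as the integral in $t$ of a product, and the $\epsilon$ is needed to give both factors a bounded Littlewood--Paley--Stein functional. In the bilinear form of $T_X$ one factor has only a maximal function. We cut $X$ along the level sets of a maximal function, and show that at each level and each scale the form is controlled by squares of quantities which can be summed (Sections \ref{sec2} and \ref{sec3}). The regularized Hodge decomposition used there is borrowed from \cite{HKMP}, and the weights are suggested by the Bellman function of Nazarov and Treil \cite{NT}.

For \eqref{cmm} with $p=2$ we follow the plan of \cite{AAAHK}. We prove a square function estimate by a local $T(b)$ theorem, with Poisson kernels as test functions, and we estimate these by the Rellich identity as in \cite{JK}. Local $T(b)$ theorems \cite{Christ,AHLMT} rest on a stopping time argument with dyadic cubes. Our main new tool is a version in which cubes are replaced by non-negative Sobolev functions (Section \ref{sec4}). The passage to $p\ne2$ in Section \ref{sec6} adapts the obstacle method of \cite{OSS,CJLL}.

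\smallskip
Functions are real-valued except when we take Fourier transforms. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(M)$, $|E|$ for the volume of $E$, and $W=W^{1,2}(M)=D(\Delta^{1/2})$. A prime on a function of $t$ denotes $\partial_t$. We use freely that $\nabla f=0$ a.e.\ on $\{f=0\}$ for $f\in W$. We also use the maximal ergodic theorem: the maximal operators of the Poisson semigroup and of the resolvents of a symmetric sub-Markovian semigroup are bounded on $L^p$, $1<p<\infty$, with norm depending only on $p$ (see \cite{St70}).

\section{Weighted Littlewood--Paley--Stein functionals}\label{sec2}

Let $p,q\in(1,\infty)$ be conjugate exponents, $P_t=e^{-t\Delta^{1/2}}$ and $D=(\nabla,\partial_t)$. In this section and the next, $\iint$ is the integral over $M\times(0,\infty)$ with respect to $dx\,dt$, and $C$ depends only on $p$.

\begin{proposition}\label{weights}
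Let $f,g\in L^1\cap L^\infty$ be non-negative with $\|f\|_p=\|g\|_q=1$, and set $u=P_tf$, $v=P_tg$. There are $N\in L^2(M)$ and a function $\rho$ on $M\times(0,\infty)$ with $0<\rho(x,t)\le N(x)$ such that, for $k=0,1,2$,
\begin{gather}
t^k|\partial_t^ku|\le\rho^{2/p},\qquad t^k|\partial_t^kv|\le\rho^{2/q},\label{w1}\\
\|N\|^2+\iint t\,|D\rho|^2\le C,\label{w2}\\
\iint t^{2k+1}\Big(\rho^{2-4/p}|D\partial_t^ku|^2+\rho^{2-4/q}|D\partial_t^kv|^2\Big)\le C.\label{w3}
\end{gather}
\end{proposition}

\begin{proof}
We begin with Stein's classical computation \cite{St70}. Define $\Phi_n$ on $[0,\infty)$ by $\Phi_n(0)=\Phi_n'(0)=0$ and $\Phi_n''(r)=\min(n,p(p-1)r^{p-2})$. The function $m(t)=\int_M\Phi_n(P_tf)$ is non-negative and bounded. Since $u''=\Delta u$, we have $m''=\int_M\Phi_n''(u)|Du|^2\ge0$, and so $\int_0^\infty tm''\,dt\le m(0)\le1$. Let $n\to\infty$ and argue in the same way with $v$. For $\Psi=u^{p/2}+v^{q/2}$ this gives $\iint t|D\Psi|^2\le C$. Set
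$$\rho(x,t)=c\,\sup_{s\ge t}\int_{1/4}^{1/2}\Psi(x,rs)\frac{dr}r,\qquad N(x)=c\,\sup_{t>0}\Psi(x,t).$$
Then $\rho$ is positive, bounded and non-increasing in $t$, and $\|N\|\le C$ by the maximal theorem. The supremum may be taken over $s=t+\sigma$ with $\sigma\ge0$ rational. Hence
$$|D\rho(x,t)|\le c\int_{1/4}^\infty|D\Psi|(x,rt)\frac{dr}r\quad\text{a.e.},$$
and \eqref{w2} follows from Minkowski's inequality. Next,
$$P_t=\frac1{2\sqrt\pi}\int_0^\infty te^{-t^2/4s}e^{-s\Delta}s^{-3/2}\,ds,\qquad t^k|\partial_t^k(te^{-t^2/4s})|\le Cte^{-t^2/16s}.$$
Therefore $t^k|\partial_t^kP_tf|\le CP_{rt}f$ for $\frac14\le r\le\frac12$, and likewise for $g$. This gives \eqref{w1} if $c=c(p)$ is large enough.

By symmetry it suffices to prove \eqref{w3} for $v$. Let $\epsilon>0$, $\omega=\max(\rho,\epsilon)^{2-4/q}$, $y=\partial_t^kv$ and $I_k=\iint t^{2k+1}\omega|Dy|^2$. Since $\omega$ is bounded, the spectral theorem shows that $I_k<\infty$ and that $t^{2k+1}\la y',\omega y\ra\to0$ as $t\to0$ and as $t\to\infty$. Multiplying $y''=\Delta y$ by $t^{2k+1}\omega y$ and integrating by parts, we get
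\begin{equation}\label{Ik}
I_k=-\iint t^{2k+1}y\,Dy\cdot D\omega-(2k+1)\int_0^\infty t^{2k}\la\omega y,y'\ra\,dt.
\end{equation}
By \eqref{w1}, $t^k|y||D\omega|\le2\omega^{1/2}|D\rho|$, so the first term is at most $CI_k^{1/2}$. For $k\ge1$ the second term is at most $5I_k^{1/2}I_{k-1}^{1/2}$. For $k=0$, one more integration by parts bounds it by
$$\frac12\sup_t\int_M\omega v^2+\frac12\iint v^2|\partial_t\omega|.$$
Since $\rho$ is non-increasing in $t$, we have $v^2|\partial_t\omega|\le-\partial_t(\rho^2)$. Also $\omega v^2\le N^2$ if $q\le2$, and $\omega v^2\le N^2+\epsilon^{2-4/q}v^2$ if $q>2$. For small $\epsilon$ we obtain successively $I_0,I_1,I_2\le C$, and Fatou's lemma ends the proof.
\end{proof}

\section{The commutator inequality}\label{sec3}

\begin{theorem}\label{thmA}
Let $p\in(1,\infty)$. There is a constant $C_p$, depending only on $p$, such that the following hold.
\begin{enumerate}
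\item For every bounded measurable vector field $X$, the integral \eqref{TX} converges weakly on $L^2$ as an improper integral, and $\|T_Xf\|_p\le C_p\|X\|_\infty\|f\|_p$ for $f\in L^2\cap L^p$.
\item For every bounded Lipschitz function $a$ and every $f\in W\cap L^p$,
$$\|\Delta^{1/2}(af)-a\Delta^{1/2}f\|_p\le C_p\|\nabla a\|_\infty\|f\|_p.$$
\end{enumerate}
\end{theorem}

The proof is based on an estimate at a single scale. What matters is that $\|\phi\|$ does not appear on its right hand side.

\begin{lemma}\label{scale}
Let $X$ be a square integrable vector field with $|X|\le1$. For $t>0$ let $z_t\in W$ be the solution of
\begin{equation}\label{z}
\la z_t,\zeta\ra+\la t\nabla z_t,t\nabla\zeta\ra=\la X,t\nabla\zeta\ra,\qquad\zeta\in W.
\end{equation}
Then $\int_0^\infty\|z_t\|^2\frac{dt}t\le\frac12\|X\|^2$. Suppose that $\phi,\eta\in W$ and $\psi\in D(\Delta)$, that $|\phi|,|\eta|\le1$, and that $\eta=\psi$ on $\{\phi\ne0\}$. Then, with an absolute constant $C$,
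$$|\la\phi X,t\nabla\psi\ra|\le C\big(\|z_t\|^2+\|t\nabla\phi\|^2+\|\eta\|^2+\|t\nabla\eta\|^2+\|\phi\,t^2\Delta\psi\|^2\big).$$
\end{lemma}

\begin{proof}
There is $h\in L^2$ with $\|h\|\le\|X\|$ and $\la X,\nabla\zeta\ra=\la h,\Delta^{1/2}\zeta\ra$ for $\zeta\in W$. Then $z_t=t\Delta^{1/2}(1+t^2\Delta)^{-1}h$, and the first assertion follows from the spectral theorem.

Write $\partial=t\nabla$ and $z=z_t=\xi+\sigma$, where $\xi=\max(-1,\min(z,1))$. Taking $\zeta=\sigma$ in \eqref{z} gives $\|\partial\sigma\|^2\le|\{|z|>1\}|^{1/2}\|\partial\sigma\|$, so that
\begin{equation}\label{z1}
\|\partial\sigma\|\le\|z\|.
\end{equation}
Taking $\zeta=\eta^2\xi$ gives
$$\|\eta\,\partial\xi\|^2\le\int_M\eta^2X\cdot\partial\xi+2\int_M\eta\xi\,(X-\partial\xi-\partial\sigma)\cdot\partial\eta,$$
and hence
\begin{equation}\label{z2}
\|\eta\,\partial\xi\|^2\le C(\|\eta\|^2+\|\partial\eta\|^2+\|z\|^2).
\end{equation}
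Now $\phi\,\partial\psi=\partial(\phi\eta)-\eta\,\partial\phi$. By \eqref{z} with $\zeta=\phi\eta$,
$$\la\phi X,\partial\psi\ra=\la z,\phi\eta\ra+\la\partial\sigma,\partial(\phi\eta)\ra-\la\eta X,\partial\phi\ra+\la\partial\xi,\partial(\phi\eta)\ra.$$
The last term equals
$$\la\eta\,\partial\xi,\partial\phi\ra-\la\xi\,\partial\phi,\partial\eta\ra+\la\partial(\xi\phi),\partial\eta\ra,$$
and $\la\partial(\xi\phi),\partial\eta\ra=\la\partial(\xi\phi),\partial\psi\ra=\la\xi,\phi\,t^2\Delta\psi\ra$. Each of the six terms has the required bound by the Cauchy--Schwarz inequality, \eqref{z1} and \eqref{z2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume $|X|\le1$. Let $f,g\in L^2$, $u=P_tf$ and $v=P_tg$. The quantity $t\la uX,\nabla v\ra$ is bounded by $\|f\|\|g\|$ and tends to $0$ at $0$ and at $\infty$. Moreover
\begin{equation}\label{parts}
\la uX,\nabla v\ra=\frac d{dt}\big(t\la uX,\nabla v\ra\big)-t\la u'X,\nabla v\ra-t\la uX,\nabla v'\ra.
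\end{equation}
We claim that for $f,g\in L^1\cap L^\infty$,
\begin{equation}\label{claim}
\int_0^\infty\big(|\la u'X,\nabla v\ra|+|\la uX,\nabla v'\ra|\big)\,t\,dt\le C\|f\|_p\|g\|_q.
\end{equation}
For $p=2$ this shows that the truncations of \eqref{TX} are uniformly bounded on $L^2$ and converge weakly. Assertion 1 then follows by duality.

To prove \eqref{claim}, we may take $f,g$ as in Proposition \ref{weights}. Since $\rho^{2-4/p}\rho^{2-4/q}=1$, the first term is bounded by \eqref{w3} with $k=0$. For the second, choose $\chi\in C_c^\infty(\frac12,2)$ and $\tilde\chi\in C_c^\infty(\frac14,4)$ with values in $[0,1]$, such that $\sum_{j\in\mathbb Z}\chi(2^{-j}r)=1$ for $r>0$ and $\tilde\chi=1$ on $[\frac12,2]$. Put $\lambda_j=2^{j+2}$ and
$$\phi_j=\lambda_j^{-2/p}\chi(2^{-j}\rho)\,u,\qquad\psi_j=\lambda_j^{-2/q}\,tv',\qquad\eta_j=\tilde\chi(2^{-j}\rho)\,\psi_j.$$
The field $X_j=X1_{\{N>2^{j-1}\}}$ is square integrable and \emph{does not depend on $t$}. Let $z_{j,t}$ be the corresponding solution of \eqref{z}. We have
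$$t^2\la uX,\nabla v'\ra=\sum_j\lambda_j^2\la\phi_jX_j,t\nabla\psi_j\ra,$$
and by \eqref{w1} Lemma \ref{scale} applies to each term, for a.e.\ $t$. Both $\phi_j$ and $\eta_j$ vanish outside $\{\lambda_j/16<\rho<\lambda_j\}$, and these sets have bounded overlap. Using \eqref{w1} again when the gradient falls on $\rho$, we obtain
\begin{align*}
t^2|\la uX,\nabla v'\ra|\le{}&C\sum_j\lambda_j^2\|z_{j,t}\|^2+C\int_Mt^2\big(|\nabla\rho|^2+\rho^{2-4/p}|\nabla u|^2\big)\\
&+C\int_M\rho^{2-4/q}\big(t^2|v'|^2+t^4|\nabla v'|^2+t^6|v'''|^2\big).
\end{align*}
Integrate with respect to $dt/t$. The sum contributes at most
$$C\sum_j\lambda_j^2\,|\{N>2^{j-1}\}|\le C\|N\|^2,$$
and the other terms are bounded by \eqref{w2} and \eqref{w3}. This proves \eqref{claim}.

For assertion 2, let $f,g\in W$ and $c(t)=\la au,\Delta^{1/2}v\ra-\la a\Delta^{1/2}u,v\ra$. Then $c(0)=\la[\Delta^{1/2},a]f,g\ra$, $c(\infty)=0$, and
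$$-c'(t)=\la au,\Delta v\ra-\la\Delta u,av\ra=\int_M\nabla a\cdot(u\nabla v-v\nabla u).$$
Hence $[\Delta^{1/2},a]=T_{\nabla a}^*-T_{\nabla a}$ on $W$, and we apply assertion 1 with both exponents $p$ and $q$.
\end{proof}

\begin{remark}\rm
By density, bounded Lipschitz functions are multipliers of the domain of $\Delta^{1/2}$ in $L^p$, for every $p\in(1,\infty)$. This holds even when that domain is not $W^{1,p}(M)$.
\end{remark}

\section{A local \texorpdfstring{$T(b)$}{T(b)} theorem without cubes}\label{sec4}

From now on $\kappa>0$ is fixed, and
$$\Gamma f=(\nabla f,\kappa f),\qquad\cL=\Gamma^*\Gamma=\Delta+\kappa^2,\qquad R_t=(1+t^2\cL)^{-1}.$$
Let $W_+$ be the set of non-negative $\varphi\in W$ with $\|\varphi\|=1$. We think of $\varphi\in W_+$ as a cube of side length
$$\ell(\varphi)=1/\|\Gamma\varphi\|.$$

\begin{theorem}\label{Tb}
Let $\tau>0$ and $t_k=2^{-k}\tau$ for $0\le k\le n$. Let $\gamma_k$ be measurable functions with $|\gamma_k|\le1$. Suppose there is $C_0\ge1$ such that for each $\varphi\in W_+$ one can find $b\in L^2$ with
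\begin{equation}\label{test}
\|b\|\le C_0,\qquad\la b,\varphi\ra\ge1,\qquad\sum_{t_k\le\ell(\varphi)}\|\gamma_kR_{t_k}b\|^2\le C_0^2.
\end{equation}
Then $\sum_k\|\gamma_kR_{t_k}h\|^2\le C\|h\|^2$ for all $h\in L^2$, where $C$ depends only on $C_0$.
\end{theorem}

The role of the Carleson constant is played by the finite number
$$\cC=\sup_{\varphi\in W_+}\ \sum_{t_k\le\ell(\varphi)}\|\gamma_k\varphi\|^2.$$
We need a Carleson embedding whose leading constant is arbitrarily close to $\cC$.

\begin{lemma}\label{embed}
For $0<\epsilon\le1$ and non-negative $\phi_0,\dots,\phi_n\in W$,
$$\sum_k\|\gamma_k\phi_k\|^2\le(1+\epsilon)^2\,\cC\,\big\|\max_k\phi_k\big\|^2+100\,\epsilon^{-2}\sum_kt_k^2\|\Gamma\phi_k\|^2.$$
\end{lemma}

\begin{proof}
For $0\le\psi\in W$ and any $j$,
\begin{equation}\label{one}
\sum_{k\ge j}\|\gamma_k\psi\|^2\le\cC\|\psi\|^2+\tfrac43t_j^2\|\Gamma\psi\|^2.
\end{equation}
Indeed, the terms with $t_k\|\Gamma\psi\|\le\|\psi\|$ add up to at most $\cC\|\psi\|^2$, and every other term is at most $t_k^2\|\Gamma\psi\|^2$.

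For $x,y\ge0$ let $s(x,y)$ be the unique $s\ge0$ such that $s^2=x^2+\epsilon^{-2}(y-s)_+^2$. Then $x\le s\le\max(x,y)$. Implicit differentiation gives
$$\big(s+\epsilon^{-2}(y-s)_+\big)\,ds=x\,dx+\epsilon^{-2}(y-s)_+\,dy,$$
so $s$ is $1$-Lipschitz in each variable. Define functions on $M$ by
$$s_{-1}=0,\qquad s_k=s(s_{k-1},\phi_k),\qquad\psi_k=\epsilon^{-1}(\phi_k-s_k)_+.$$
They satisfy
$$s_k^2=\sum_{j\le k}\psi_j^2,\qquad\phi_k\le s_k+\epsilon\psi_k\le(1+\epsilon)s_k,\qquad s_n\le\max_k\phi_k.$$
Moreover $\|\Gamma s_k\|\le\|\Gamma s_{k-1}\|+\|\Gamma\phi_k\|$, and hence $\|\Gamma\psi_k\|\le2\epsilon^{-1}\sum_{j\le k}\|\Gamma\phi_j\|$. Young's inequality for sequences gives $\sum_kt_k^2\|\Gamma\psi_k\|^2\le16\epsilon^{-2}\sum_kt_k^2\|\Gamma\phi_k\|^2$. It remains to apply \eqref{one} in
$$\sum_k\|\gamma_k\phi_k\|^2\le(1+\epsilon)^2\sum_j\sum_{k\ge j}\|\gamma_k\psi_j\|^2.$$
\end{proof}

The stopping time is replaced by a weighted form of Hopf's maximal lemma.

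\begin{lemma}\label{hopf}
Let $g\in L^2$, $\varphi\in W_+$, $J\subset\{0,\dots,n\}$ and $E=\bigcup_{k\in J}\{R_{t_k}g>0\}$. Then
$$\int_Eg\varphi\ge-\|g\|\,\|\nabla\varphi\|\sum_{k\in J}t_k.$$
\end{lemma}

\begin{proof}
Let $v_k=t_k^2R_{t_k}g$ and $v=(v_k)_{k\in J}$. Then $\|\nabla v_k\|\le t_k\|g\|$, and $\Delta v_k\le g$ on $\{v_k>0\}$. For $r\ge3$ and $\delta>0$, the function $\Phi(\xi)=(\delta^r+\sum_{k\in J}(\xi_k)_+^r)^{1/r}$ is convex and has bounded second derivatives. We have $0\le\partial_k\Phi\le1$, with $\partial_k\Phi=0$ when $\xi_k\le0$. For $\varphi_m=\min(\varphi,m)$, integration by parts and convexity give
\begin{align*}
\int_Mg\varphi_m\sum_k\partial_k\Phi(v)&\ge\sum_k\la\Delta v_k,\varphi_m\partial_k\Phi(v)\ra\\
&\ge\sum_k\int_M\partial_k\Phi(v)\,\nabla v_k\cdot\nabla\varphi_m\ge-\|g\|\,\|\nabla\varphi\|\sum_kt_k.
\end{align*}
As $\delta\to0$ and then $r\to\infty$, the sum $\sum_k\partial_k\Phi(v)$ converges boundedly to $1_E$. Finally let $m\to\infty$.
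\end{proof}

\begin{proof}[Proof of Theorem \ref{Tb}]
Here $C$ depends only on $C_0$. Fix $\varphi\in W_+$ and $b$ as in \eqref{test}. Put $g=\frac12\varphi-b$ and $J=\{k:t_k\le\ell(\varphi)/(16C_0)\}$. Since $\|g\|\le2C_0$, Lemma \ref{hopf} gives $\int_Eg\varphi\ge-\frac14$. On the other hand $\la g,\varphi\ra\le-\frac12$. Hence $\int_{M\setminus E}g\varphi\le-\frac14$, which forces
$$\|\varphi1_{M\setminus E}\|\ge\frac1{8C_0}.$$
Set $\phi_k=\min\{\varphi,(\frac12\varphi+R_{t_k}g)_+\}$ for $k\in J$, and $\phi_k=0$ otherwise. Then $\phi_k\le\varphi$ everywhere and $\phi_k\le\frac12\varphi$ outside $E$. Therefore
$$\big\|\max_k\phi_k\big\|^2\le1-\frac3{256C_0^2}=:\nu,\qquad\sum_kt_k^2\|\Gamma\phi_k\|^2\le C,$$
the second bound coming from the spectral theorem. For $k\in J$ we also have
$$\varphi\le\phi_k+|R_{t_k}b|+\tfrac12|\varphi-R_{t_k}\varphi|,\qquad\|\varphi-R_{t_k}\varphi\|\le t_k/\ell(\varphi).$$
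At most $C$ indices outside $J$ satisfy $t_k\le\ell(\varphi)$. Choose $\epsilon=\epsilon(C_0)$ such that $\theta=(1+\epsilon)\nu^{1/2}<1$. By \eqref{test} and Lemma \ref{embed},
$$\Big(\sum_{t_k\le\ell(\varphi)}\|\gamma_k\varphi\|^2\Big)^{1/2}\le\theta\,\cC^{1/2}+C.$$
Taking the supremum over $\varphi$ gives $\cC\le C$. The theorem now follows from Lemma \ref{embed} with $\phi_k=|R_{t_k}h|$, the maximal theorem and the spectral theorem.
\end{proof}

\section{Riesz transforms on Lipschitz graphs}\label{sec5}

Let $a:M\to\RR$ be Lipschitz, and put $A=\nabla a$, $L=\|A\|_\infty$ and $w=1+|A|^2$. In this section $C$ depends only on $L$. We flatten the graph by setting $U(x,t)=u(x,t+a(x))$, and we view $U$ as a function of $t$ with values in $L^2(M)$. The form of $\cL-\partial_t^2$ on $\cH=W^{1,2}(M\times\RR)$ becomes
$$\cE(U,\Phi)=\int_\RR\big(\la\Gamma U-AU',\Gamma\Phi-A\Phi'\ra+\la U',\Phi'\ra\big)\,dt,$$
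where $A$ is identified with $(A,0)$. For $h\in L^2(M)$, the single layer potential is the unique $U=\cS h\in\cH$ such that
$$\cE(U,\Phi)=\la h,\Phi(0)\ra,\qquad\Phi\in\cH.$$
The gradient of $u$ at height $t$ above the graph is $(\nabla U(t)-AU'(t),U'(t))$.

\begin{theorem}\label{thmB}
Let $h\in L^2(M)$ and $U=\cS h$. Then
$$\sup_{t\ne0}\big(\|\Gamma U(t)\|^2+\|U'(t)\|^2\big)+\int_{\RR\setminus\{0\}}\big(\|\Gamma U'\|^2+\|U''\|^2\big)|t|\,dt\le C\|h\|^2.$$
The function $U$ is continuous from $\RR$ to $W$, and the limits $U'(0\pm)$ exist in $L^2$. In particular
$$\cR_\pm h=\big(\nabla U(0)-AU'(0\pm),\,U'(0\pm)\big)$$
is bounded on $L^2$, with a bound depending only on $L$.
\end{theorem}

We first record some elementary facts. A \emph{solution} on an open interval $I$ is a function $Y$, locally (in $t\in I$) in $\cH$, with $\cE(Y,\Phi)=0$ whenever $\Phi\in\cH$ has compact support in $I$. For a cut-off function $\chi(t)$ one has $\cE(\chi Y,\chi Y)=\int\|\sqrt w\,\chi'Y\|^2dt$. Applying this to difference quotients, we see that $Y\in C^\infty(I;W)$ and that its derivatives are solutions. For $Y=\cS h$, all derivatives are square integrable on $\{|t|>\epsilon\}$ with values in $W$. In terms of the conormal derivative $F_Y=wY'-A\cdot\nabla Y$, the equation reads
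\begin{equation}\label{eq}
\la F_Y',\zeta\ra=\la\Gamma Y-AY',\Gamma\zeta\ra,\qquad\zeta\in W.
\end{equation}
Taking $\zeta=Y'$ gives $\la wY'',Y'\ra=\la\Gamma Y,\Gamma Y'\ra$. By polarization, for any two solutions,
$$\cB(Y,V)=\la wY',V'\ra-\la\Gamma Y,\Gamma V\ra$$
is constant on $I$. For a solution of finite energy on a half-line the constant is $0$. This is the Rellich identity
\begin{equation}\label{rellich}
\|\sqrt w\,Y'(t)\|=\|\Gamma Y(t)\|.
\end{equation}

Now take the Fourier transform in $t$. The form $\cE$ becomes $q_\lambda(f)=\|(\Gamma-i\lambda A)f\|^2+\lambda^2\|f\|^2$, which is the form of $e^{i\lambda a}(\cL+\lambda^2)e^{-i\lambda a}$. Thus the distribution $(\cS h)''$ has Fourier transform $-K_\lambda h$, where
$$K_\lambda=e^{i\lambda a}R_{1/|\lambda|}e^{-i\lambda a}.$$

\begin{lemma}\label{basic}
Let $U=\cS h$ and $Z=\cS g$ with $h,g\in L^2$. Then
\begin{gather}
\|U''(t)\|\le C|t|^{-1}\|h\|,\qquad t\ne0,\label{size}\\
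|\la U'''(t+r),g\ra|\le C\|U''(t)\|\,\|Z''(-r)\|,\qquad t,r>0.\label{factor}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\lambda^k\partial_\lambda^kq_\lambda(f)|\le Cq_\lambda(f)$ for $k=1,2$, and $\lambda^2\|f\|^2\le q_\lambda(f)$. Differentiating the inverse of the associated operator, we get $\|\partial_\lambda^kK_\lambda\|_{2\to2}\le C|\lambda|^{-k}$ for $k\le2$. Split the inverse Fourier transform smoothly at $|\lambda|\approx1/|t|$ and integrate by parts twice in the outer part. This gives \eqref{size}.

Let $s=t+r$ and $V=Z(\cdot-s)$. Take a smooth function $\chi$ equal to $0$ near $(-\infty,0]$ and to $1$ near $[s,\infty)$. Since $U'$ is a solution on $(0,\infty)$,
$$\la U'(s),g\ra=\cE(V,\chi U')-\cE(U',\chi V)=\int_0^s\chi'\,\big(\la F_V,U'\ra-\la F_U',V\ra\big).$$
By \eqref{eq} the expression in parentheses is $\cB(U,V)$, which is constant on $(0,s)$. Hence
$$\la U'(t+r),g\ra=\la wU'(t),Z'(-r)\ra-\la\Gamma U(t),\Gamma Z(-r)\ra.$$
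Differentiate once in $t$ and once in $r$, and use \eqref{rellich} for $U'$ and $Z'$. We obtain \eqref{factor}.
\end{proof}

The test functions are Poisson kernels of a strip.

\begin{lemma}\label{poisson}
For every $\varphi\in W_+$ there is $b\in L^2$ such that $\|b\|\le C$, $\la b,\varphi\ra\ge\frac12$, and $\|(\cS b)''(t)\|\le C/\ell(\varphi)$ for all $t>0$.
\end{lemma}

\begin{proof}
Changing $(a,t)$ into $(-a,-t)$, it is enough to get the last estimate for $t<0$. Put $\ell=\ell(\varphi)$ and $s=\ell/(16(3+2L^2))$. Let $V\in\cH$ vanish for $t\notin(0,\ell)$ and satisfy $\cE(V,\Phi)=\la\varphi,\Phi(s)\ra$ for all $\Phi\in\cH$ which vanish for $t\notin(0,\ell)$. Since $\|V(s)\|^2\le s\,\cE(V,V)$, we have $\cE(V,V)\le s$. We claim that there are $b,\tilde b\in L^2$, of norm at most $1+L^2$, such that
\begin{equation}\label{green}
\cE(V,\Phi)=\la\varphi,\Phi(s)\ra-\la b,\Phi(0)\ra-\la\tilde b,\Phi(\ell)\ra,\qquad\Phi\in\cH.
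\end{equation}

Take increasing finite dimensional subspaces $W_m$ with dense union in $W$. Let $V_m$ solve the same variational problem among $W_m$-valued functions. Then $V_m\to V$ in $\cH$ and $\cE(V_m,V_m)\le s$. On each of $[0,s]$ and $[s,\ell]$, the function $V_m$ solves \eqref{eq} for $\zeta\in W_m$. This is a linear ordinary differential equation with positive definite leading coefficient. So $V_m$ is smooth on each of these intervals and $\cB(V_m,V_m)$ is constant there. As $V_m(0)=0$,
$$\|\sqrt w\,V_m'(0+)\|^2=\frac1s\int_0^s\cB(V_m,V_m)\,dt\le\frac{1+L^2}s\,\cE(V_m,V_m)\le1+L^2,$$
and the same bound holds at $\ell$. Integration by parts gives \eqref{green} for $V_m$ and $W_m$-valued $\Phi$, with $wV_m'(0+)$ and $-wV_m'(\ell-)$ in place of $b$ and $\tilde b$. The claim follows by taking weak limits.

By \eqref{green}, $V(t)=(\cS\varphi)(t-s)-(\cS b)(t)-(\cS\tilde b)(t-\ell)$. This vanishes for $t<0$, so \eqref{size} gives $\|(\cS b)''(t)\|\le C/\ell$ there. Finally, use \eqref{green} with $\Phi$ equal to $(1-t/\ell)\varphi$ on $[0,\ell]$. The energy of $\Phi$ on $[0,\ell]$ is at most $(3+2L^2)/\ell$. Hence $|\cE(V,\Phi)|\le\frac14$ and $\la b,\varphi\ra\ge1-s/\ell-\frac14\ge\frac12$.
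\end{proof}

\begin{proposition}\label{square}
For $h\in L^2$ and $U=\cS h$, we have $\int_{\RR\setminus\{0\}}\|U''(t)\|^2|t|\,dt\le C\|h\|^2$.
\end{proposition}

\begin{proof}
By symmetry we consider only $t>0$. We first average in $t$, in order to obtain an operator whose kernel is dominated by sub-Markovian kernels. Let $0\le\psi\in C_c^\infty(1,1+\delta)$ have integral $1$, and set
$$\Theta_th=\int\psi(r)\,tU''(rt)\,dr=\int_\RR m(\mu)K_{\mu/t}h\,d\mu,\qquad m(\mu)=-\frac1{2\pi}\int\psi(r)e^{i\mu r}dr.$$
By Lemma \ref{basic}, $\|U'''(s)\|\le Ct^{-1}\|U''(t/2)\|$ for $s\ge t$. Put $y(t)=\|tU''(t)\|$. If $\delta=\delta(L)$ is small enough, then $y(t)\le\|\Theta_th\|+\frac12y(t/2)$. Since $y$ is bounded by \eqref{size}, iteration gives $y(t)\le\sum_{j\ge0}2^{-j}\|\Theta_{2^{-j}t}h\|$. It therefore suffices to show that
\begin{equation}\label{goal}
\sum_{k=0}^n\|\Theta_{t_k}h\|^2\le C\|h\|^2,\qquad t_k=2^{-k}\tau,
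\end{equation}
uniformly in $\tau$ and $n$. Indeed, averaging over $\tau$ then bounds $\int_0^\infty\|\Theta_th\|^2\frac{dt}t$.

The resolvent $R_{1/|\lambda|}$ has a symmetric sub-Markovian kernel $r_\lambda$, which is also the modulus of the kernel of $K_\lambda$. Hence $K_\lambda1$ is well defined, $|K_\lambda1|\le1$, and for $\phi\in W$,
\begin{align*}
\|K_\lambda\phi-\phi K_\lambda1\|^2&\le\int_M\int_Mr_\lambda(x,y)|\phi(y)-\phi(x)|^2dy\,dx\\
&\le2\la(1-R_{1/|\lambda|})\phi,\phi\ra\le|\lambda|^{-1}\|\cL^{1/4}\phi\|^2.
\end{align*}
Also $K_\lambda$ is self-adjoint and $\|\Gamma K_\lambda\|_{2\to2}\le(1+L)|\lambda|$. As $1-R_t=t^2\Gamma^*\Gamma R_t$, this gives
$$\|K_\lambda(1-R_t)h\|\le(1+L)|\lambda|\,t^2\|\Gamma R_th\|.$$
Let $\gamma_t=\int m(\mu)K_{\mu/t}1\,d\mu$, so that $|\gamma_t|\le\|m\|_1\le C$. Since $m$ is a Schwartz function, the two estimates (the first with $\phi=R_th$) yield
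$$\|\Theta_th-\gamma_tR_th\|\le C\big(\|(t^2\cL)^{1/4}R_th\|+\|(t^2\cL)^{1/2}R_th\|\big).$$
By the spectral theorem,
\begin{equation}\label{principal}
\sum_k\|\Theta_{t_k}h-\gamma_{t_k}R_{t_k}h\|^2\le C\|h\|^2,\qquad h\in L^2.
\end{equation}

Given $\varphi\in W_+$, the function $b$ of Lemma \ref{poisson} satisfies $\|\Theta_tb\|\le Ct/\ell(\varphi)$. By \eqref{principal} applied to $b$, the function $2b$ satisfies \eqref{test} for the multipliers $|\gamma_{t_k}|/\|m\|_1$, with $C_0$ depending only on $L$. Theorem \ref{Tb} and \eqref{principal} now give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Again we consider $t>0$. We have $U'(T)\to0$ as $T\to\infty$, and by Proposition \ref{square}, $TU''(T)\to0$ along a sequence. Taylor's formula gives
$$\la U'(t),g\ra=\int_0^\infty(s-t)_+\la U'''(s),g\ra\,ds.$$
By \eqref{factor}, $|\la U'''(s),g\ra|\le C\|U''(s/2)\|\|Z''(-s/2)\|$ with $Z=\cS g$. Proposition \ref{square}, applied to $h$ and to $g$, shows that the integral converges absolutely and that $\|U'(t)\|\le C\|h\|$. In the same way, for $0<r<t$,
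$$\|U'(t)-U'(r)\|^2\le C\int_0^\infty\min(1,t/s)^2\|U''(s/2)\|^2s\,ds,$$
which tends to $0$ with $t$. The assertions on $\Gamma U$ and $\Gamma U'$ follow from \eqref{rellich}, applied to $U$, to $U'$ and to $U(\cdot+t-r)-U$. Since $U$ is continuous with values in $L^2$, its limit in $W$ at $0$ is $U(0)$.
\end{proof}

Write $S_\pm h=U'(0\pm)$ for the vertical component of $\cR_\pm h$. Let $\chi\in C_c^\infty(\RR)$ with $\chi(0)=1$ and let $\zeta\in W$. Testing the definition of $\cS$ with $\chi(t/\epsilon)\zeta$ and letting $\epsilon\to0$, we get the jump relation
\begin{equation}\label{jump}
h=F_U(0-)-F_U(0+)=w(S_-h-S_+h).
\end{equation}
The symmetry of $\cE$ gives $\la(\cS h)(t),g\ra=\la h,(\cS g)(-t)\ra$, and hence
\begin{equation}\label{adjoint}
S_+^*=-S_-.
\end{equation}
As a consequence we obtain a version of Dahlberg's theorems \cite{Da77,Da80} over any complete manifold.

\begin{corollary}
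For every $f\in L^2(M)$ there is a solution $Y$ on $(0,\infty)$ such that $Y(t)\to f$ in $L^2$ as $t\to0$ and
$$\sup_{t>0}\|Y(t)\|^2+\int_0^\infty\big(\|\Gamma Y\|^2+\|Y'\|^2\big)\,t\,dt\le C\|f\|^2.$$
\end{corollary}

\begin{proof}
We argue as in \cite{Ver}. By \eqref{rellich}, $\|\sqrt w\,S_+h\|=\|\Gamma U(0)\|=\|\sqrt w\,S_-h\|$. Then \eqref{jump} gives $\|h\|\le C\|S_\pm h\|$ for both signs, and $S_+$ is invertible by \eqref{adjoint}. Take $Y=(\cS S_+^{-1}f)'$.
\end{proof}

\section{The case \texorpdfstring{$p\ne2$}{p different from 2}}\label{sec6}

\begin{theorem}\label{thmC}
\begin{enumerate}
\item The operators $\cR_\pm$ are of weak type $(1,1)$ and bounded on $L^p(M)$ for $p\in(1,2]$.
\item Their vertical components $S_\pm$ are bounded on $L^p(M)$ for all $p\in(1,\infty)$.
\item If $M=\RR^n$, then $\cR_\pm$ are bounded on $L^p$ for all $p\in(1,\infty)$.
\end{enumerate}
All the bounds depend only on $p$ and $L$.
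\end{theorem}

We need an obstacle decomposition in the manner of \cite{OSS,CJLL} which also controls the vertical derivatives. For assertion 3 we allow $\RR^d$-valued densities, on which $\cS$ acts componentwise.

\begin{lemma}\label{obstacle}
Let $h\in L^1\cap L^2(M;\RR^d)$ and $\alpha>0$. There is $g$ with $\|g\|^2\le\alpha\|h\|_1$ such that $U=\cS(h-g)$ and $E=\{U(0)\ne0\}$ satisfy
$$\alpha|E|\le\|h\|_1,\qquad\int_{M\setminus E}w\big(|U'(0+)|+|U'(0-)|\big)\le\|h\|_1.$$
\end{lemma}

\begin{proof}
The map $\beta(\xi)=\xi/\max(1,|\xi|)$ is Lipschitz and is the gradient of a convex function $j\ge0$ with $j(0)=0$. So for $c>0$ the integrand of $\cE(Y,\beta(cY))$ is non-negative. Let $U_k$ minimize
$$\frac12\cE(Y,Y)+\frac\alpha k\int_Mj(kY(0))-\la h,Y(0)\ra.$$
Then $U_k=\cS(h-g_k)$ with $g_k=\alpha\beta(kU_k(0))$. Testing with $\alpha\beta(kU_k)$ gives $\|g_k\|^2\le\la h,g_k\ra\le\alpha\|h\|_1$. Along a subsequence $g_k$ converges weakly in $L^2$ to some $g$. By Theorem \ref{thmB}, $U_k(0)\to U(0)$ weakly in $W$, and by local compactness we may assume a.e.\ convergence. It follows that $g=\alpha e$ on $E$, where $e=U(0)/|U(0)|$. Thus $\alpha^2|E|\le\|g\|^2\le\alpha\|h\|_1$.

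By \eqref{eq}, the derivative of $\la F_U(t),\beta(cU(t))\ra$ for $t\ne0$ is the integrand of $\cE(U,\beta(cU))$. Since this function of $t$ vanishes at $\pm\infty$, it is non-positive for $t>0$ and non-negative for $t<0$. Fix $r>0$, take $c=r/|t|$ and let $t\to0\pm$. We have $F_U(t)\to F_U(0\pm)$ in $L^2$, and $\beta(cU(t))\to e$ in $L^2(E)$ because $|E|<\infty$. On $M\setminus E$ we have $\nabla U(0)=0$ a.e., and $U(t)/|t|\to\pm U'(0\pm)$ in $L^2(M\setminus E)$. Therefore
$$\pm\int_Ee\cdot F_U(0\pm)+\int_{M\setminus E}w\,U'(0\pm)\cdot\beta(rU'(0\pm))\le0.$$
Let $r\to\infty$, add the two inequalities and use \eqref{jump}. The integral in the statement is at most $\int_Ee\cdot(h-g)\le\|h\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $T$ be a linear operator, bounded on $L^2$, such that for every density $f$,
\begin{equation}\label{local}
|Tf|\le w\,(|S_+f|+|S_-f|)\quad\text{a.e.\ on }\{(\cS f)(0)=0\}.
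\end{equation}
With the notation of Lemma \ref{obstacle},
$$|\{|Th|>2\alpha\}|\le|E|+\frac{\|Tg\|^2}{\alpha^2}+\frac1\alpha\int_{M\setminus E}|T(h-g)|\le\big(2+\|T\|_{2\to2}^2\big)\frac{\|h\|_1}\alpha.$$
By the Marcinkiewicz theorem $T$ is bounded on $L^p$ for $p\in(1,2]$, with a bound depending only on $p$ and $\|T\|_{2\to2}$.

The operators $\cR_\pm$ satisfy \eqref{local}, because $\nabla(\cS f)(0)$ vanishes a.e.\ where $(\cS f)(0)$ does. This proves assertion 1, and assertion 2 follows from \eqref{adjoint}.

If $M=\RR^n$, then $G_\kappa$ is a convolution kernel with odd gradient. Hence the components of $\cR_\pm$ satisfy $(\cR_\pm^i)^*=-\cR_\mp^i$ for $1\le i\le n+1$. For an $\RR^{n+1}$-valued density $f$ we get $\cR_\pm^*f=-\sum_i\cR_\mp^if_i$, which equals $(A,-1)\cdot S_\mp f$ a.e.\ on $\{(\cS f)(0)=0\}$. Thus $\cR_\pm^*$ also satisfies \eqref{local}, and assertion 3 follows by duality.
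\end{proof}

We end by restating the Euclidean result in its usual form.

\begin{corollary}
Let $\Sigma\subset\RR^{n+1}$ be the graph of an $L$-Lipschitz function, with surface measure $\sigma$. For every $p\in(1,\infty)$, the vector Riesz transform
$$f\mapsto\frac1{|\mathbb S^n|}\,{\rm p.v.}\int_\Sigma\frac{x-y}{|x-y|^{n+1}}f(y)\,d\sigma(y)$$
maps $L^p(\sigma)$ into $L^p(\sigma;\RR^{n+1})$ with norm bounded in terms of $p$ and $L$ only.
\end{corollary}

\begin{proof}
Let $f$ be bounded with compact support, and put $h(y)=\sqrt{w(y)}f(y,a(y))$. The explicit formula for the Bessel kernel gives $|\nabla G_\kappa(x)-\nabla G_0(x)|\le C_n\kappa|x|^{1-n}$, and this kernel is locally integrable on $\Sigma$. So, as $\kappa\to0$, $\cR_\pm h$ converges a.e.\ to the boundary values of the gradient of the harmonic single layer potential of $f$. By the classical jump relations (see \cite{Ver}), the principal value is the limit of $-\frac12(\cR_+h+\cR_-h)$. Since the bounds of Theorem \ref{thmC} depend neither on $\kappa$ nor on $n$, Fatou's lemma gives the result.
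\end{proof}

\end{document}
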